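# Reducible and non-hyperbolic Dehn fillings at distance three

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kang classified the simple 3-manifolds with a reducible and a toroidal Dehn filling at distance 3. We prove the same classification with "toroidal" replaced by "non-hyperbolic" and "distance 3" replaced by "distance at least 3", provided the reducible filling is not $S^1\times S^2$. The main step is that such a reducible slope has distance at most 2 from every Seifert fibred slope. This bound is sharp. The previous bound was 4.

## 1. Introduction

A compact, connected, orientable 3-manifold is *simple* if it contains no essential sphere, disc, annulus or torus. For manifolds with non-empty boundary we use "hyperbolic" to mean simple, as Thurston's theorem allows. Let $M$ be simple, let $\alpha,\beta$ be slopes on a torus component of $\partial M$, and write $\Delta=\Delta(\alpha,\beta)$.

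Suppose $M(\beta)$ is reducible. The best previous results known to me are the following.

* If $M(\alpha)$ is reducible, then $\Delta\le1$ (Gordon–Luecke [GL]). If it is boundary-reducible, then $\Delta=0$ (Scharlemann [S]). If it contains an essential annulus, then $\Delta\le 2$ (Wu [W2]).
* If $M(\alpha)$ is toroidal, then $\Delta\le3$ (Oh [O], Wu [W1]). Kang [K, Theorem 1.1] showed that if $\Delta=3$, then $M$ is one of the manifolds $M_j$, $j\geq 2$, of Eudave-Muñoz and Wu [EW], that $M(\beta)=L(2,1)\#L(3,1)$, and that $M(\alpha)$ is not Seifert fibred. Kang reports an independent proof by S. Lee.
* If $\pi_1M(\alpha)$ is finite, then $\Delta\le 1$ (Boyer–Gordon–Zhang [BGZ2]).
* If $M(\alpha)$ is a closed Seifert fibred manifold and $\beta$ is a strict boundary slope, then $\Delta\le4$ (Boyer–Culler–Shalen–Zhang [BCSZ2, Corollary 1.5]). Here *strict* means that $\beta$ is the slope of an essential surface that is neither a fibre nor a semi-fibre.

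The authors of [BCSZ2] conjecture that $M(\alpha)$ is always hyperbolic when $\Delta>3$ (their Conjecture 1.8).

We work under the hypothesis

$(*)$ *$M(\beta)$ is reducible, and if $M(\beta)\cong S^1\times S^2$ then $\beta$ is a strict boundary slope.*

It holds whenever $M(\beta)$ is a non-trivial connected sum.

**Theorem A.** *Let $M$ be simple and let $\beta$ satisfy $(*)$. If $\Delta(\alpha,\beta)\ge3$ and $M(\alpha)$ is not hyperbolic, then $\Delta(\alpha,\beta)=3$, $M$ is one of the Eudave-Muñoz–Wu manifolds $M_j$, $M(\beta)=L(2,1)\#L(3,1)$, and $M(\alpha)$ is toroidal.*

**Theorem B.** *Let $M$ be simple with $\partial M$ a torus, and let $\beta$ satisfy $(*)$. If $M(\alpha)$ is Seifert fibred, then $\Delta(\alpha,\beta)\le2$.*

Theorem B is sharp: $M_j(1)$ is Seifert fibred, $M_j(1/3)$ is reducible, and these slopes have distance 2 [EW, Lemma 4.1]. Besides lowering the bound of [BCSZ2] from 4 to 2, it covers $\mathbb RP^3\#\mathbb RP^3$ with no strictness assumption.

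Theorem A extends Kang's theorem to all non-hyperbolic fillings, and it proves the conjecture of [BCSZ2] under $(*)$. When $M(\beta)$ is reducible and $(*)$ fails, $M$ fibres over the circle with planar fibre of slope $\beta$. I do not settle that case.

*Proof of Theorem A from Theorem B.* If $M(\alpha)$ is not simple, the results above show that it is toroidal and $\Delta=3$, so Kang's theorem applies. Otherwise $M(\alpha)$ is closed, and it is Seifert fibred by geometrization. This contradicts Theorem B. ∎

To prove Theorem B, we use the centre of $\pi_1M(\alpha)$ to build a singular annulus from the core of the filling to itself. We then exclude this annulus by a Gauss–Bonnet count (§6). The count uses nested characteristic subsurfaces as in [BCSZ1], and the stackings of Louder and Wilton [LW]. The stackings play the role of the uniquely positioned subwords of Duncan and Howie [DH].

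The count does not cover $\mathbb RP^3\#\mathbb RP^3$, which is treated in §3. For $L(2,1)\#L(3,1)$ at distance 3 it needs an arithmetic input (§4). That input comes from the curve of representations used in [BCSZ2], studied here also in positive characteristic.

## 2. Reductions

From now on, assume for a contradiction that $M,\alpha,\beta$ are as in Theorem B and $\Delta\ge3$.

By the results quoted above, $M(\alpha)$ is irreducible, has infinite fundamental group, and contains no incompressible torus. So its base orbifold is $S^2(a_1,a_2,a_3)$ with $\sum 1/a_i\le1$. Its group is torsion-free, with presentation
$$\Gamma=\langle c_1,c_2,c_3,h\mid h\text{ central},\ c_i^{a_i}h^{b_i}=1,\ c_1c_2c_3=1\rangle,\qquad \gcd(a_i,b_i)=1 .$$

If $b_1(M)\ge2$, every non-hyperbolic slope has distance at most 1 from $\beta$ [BGZ1, Proposition 5.1]. So $b_1(M)=1$.

The slope $\beta$ is called *singular* if some closed essential surface in $M$ compresses in $M(\beta)$ but in no filling at distance greater than 1 from $\beta$. Such a surface would have genus at least 2, and it would separate because $b_1(M)=1$. But incompressible surfaces of genus at least 2 in $M(\alpha)$ are horizontal, hence non-separating. So $\beta$ is not singular.

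Let $K\subset M(\beta)$ be the core of the filling. Since $\beta$ satisfies $(*)$ and is not singular, [CGLS, Theorem 2.0.3, Addendum 2.0.4 and §2.1] give the following. See also [BCSZ2, Theorem 3.2, Conventions 4.3 and the proof of Lemma 4.5].

> There is an essential planar surface $P\subset M$ of slope $\beta$, with $2k\ge4$ boundary components. The capped-off sphere $\widehat P$ cuts $M(\beta)$ into punctured lens spaces $\widehat X_1,\widehat X_2$, of orders $2\le p\le q$. In each $\widehat X_i$, every non-empty subset of the $k$ arcs of $K$ has handlebody exterior.

We call $X_i=\widehat X_i\cap M$ the *sides*. An oriented arc of $K$ in $\widehat X_i$ determines an element of the cyclic group $\pi_1\widehat X_i$. We call this its *letter* and write letters additively.

Wu [W3, Theorem 3] classified such systems of arcs. In a punctured $L(n,1)$ they form one family of parallel core arcs. In a punctured $L(n,r)$ with $2\le r<n/2$ they form at most two families, parallel to the cores of the two Heegaard solid tori. We use the following consequences for a side $X$ of order $n$.

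1. Every letter generates $\mathbb Z/n$. If there are two families, their letters $\pm s,\pm s'$ are four distinct elements.
2. A neighbourhood of each family meets $X$ in a product $E\times I$. Here $E$ is a disc with one hole for each arc of the family, and $E\times\partial I\subset P$.
3. If there is one family, then $X=(E\times I)\cup W$. Here $W$ is a solid torus, attached along the outer annulus of $E\times I$, and this annulus winds $n$ times around $W$.
4. If $n=2$, then $X$ is a twisted $I$-bundle with $\partial I$-bundle $P$.

Write $F=\pi_1M(\beta)=\langle x,y\mid x^p,y^q\rangle$, and let $w\in F$ represent $K$. It is a cyclically reduced word with $2k$ syllables. Killing both $\alpha$ and $\beta$ gives a surjection
$$\Gamma\longrightarrow G=\langle x,y\mid x^p,\ y^q,\ w^{\Delta}\rangle .$$

## 3. The case $p=q=2$

**Proposition 3.1.** *We have $q\ge3$.*

*Proof.* Suppose $p=q=2$. Then $w=(xy)^k$, and $G$ is dihedral of order $2n$ with $n=k\Delta\ge6$. Both sides are twisted $I$-bundles, so the kernel of $\pi_1M\to F$ is $\pi_1P$, which has rank $2k-1$. The kernel of $F\to G$ is cyclic. Hence $\Gamma_0=\ker(\Gamma\to G)$ is generated by $2k$ elements.

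The image of $h$ is central, so it is a rotation of order at most 2. Therefore exactly two of the $c_i$, say $c_1$ and $c_2$, map to reflections. The relations then force $a_1,a_2$ to be even. So $b_1$ is odd, and $h$ maps to $1$.

Thus $\Gamma_0/\langle h\rangle$ is the group of an orientable 2-orbifold with $n$ cone points of order $a_1/2$ and $n$ of order $a_2/2$. If a prime $\ell$ divided either order, then
$$\dim H_1(\Gamma_0;\mathbb F_\ell)\ge n-1\ge 3k-1>2k,$$
which is impossible. So $a_1=a_2=2$, contrary to $\sum1/a_i\le1$. ∎

## 4. The case $(p,q,\Delta)=(2,3,3)$

**Proposition 4.1.** *If $(p,q,\Delta)=(2,3,3)$, then $w$ is conjugate to $(xy)^k$ or $(xy^{-1})^k$.*

Let $\mathbb F$ be an algebraically closed field of characteristic $0$ or $\ell\ge5$. For $t\in\mathbb F^*$ define $\rho_t:F\to PSL_2(\mathbb F)$ by
$$x\mapsto\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad y\mapsto\begin{pmatrix}0&-t^{-1}\\ t&1\end{pmatrix}.$$
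Put
$$R=xy=\begin{pmatrix}t&1\\0&t^{-1}\end{pmatrix},\qquad L=-xy^{-1}=\begin{pmatrix}t&0\\1&t^{-1}\end{pmatrix},\qquad \lambda=t+t^{-1}.$$
Since $RL\ne LR$, the matrices $x$ and $y$ do not commute.

Up to sign and conjugacy, $w$ is a product of $k$ factors $R$ or $L$. Its trace is $f(\lambda)$ for a monic polynomial $f\in\mathbb Z[\lambda]$ of degree $k$. By the trace identities, $f$ also computes this trace for any pair of determinant-one matrices with $(\operatorname{tr}x,\operatorname{tr}y,\operatorname{tr}xy)=(0,1,\lambda)$. Multiplying out gives
$$f(t+t^{-1})=t^k+r\,t^{k-2}+\dots+t^{-k}. \tag{1}$$
All coefficients are non-negative, all exponents have the parity of $k$, and $r$ is the number of occurrences of $RL$ in the cyclic word. We must show that $r=0$.

**Lemma 4.2.** *If $\lambda\in\mathbb F$ and $f(\lambda)=\pm1$, then $f'(\lambda)=0$ if and only if $a_1a_2a_3=0$ in $\mathbb F$.*

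*Proof.* Let $\rho=\rho_t$ with $t+t^{-1}=\lambda$. Then $\rho(w)$ has order 3, so $\rho$ is a representation of $G$, and hence of $\Gamma$. Let $\mathfrak g=\mathfrak{sl}_2(\mathbb F)$ with the adjoint action. It has no non-zero invariant vector. We show that each of the two conditions is equivalent to $H^1(\Gamma;\mathfrak g)\ne0$.

*The condition on $a_1a_2a_3$.* The image of $\rho$ has trivial centre. Indeed, if $\lambda=0$ the image is the symmetric group $S_3$. If $\lambda\ne0$, a lift of a central element commutes with the matrices $y$ and $xy$, because their traces are non-zero, and so it is scalar. Hence $\rho(h)=1$. Also $\rho(c_i)\ne1$, since the image is not cyclic.

A cocycle vanishes on $h$, because its value there is invariant. So cocycles correspond to triples $\xi_i\in\ker N_i$ with $\xi_1+c_1\xi_2+c_1c_2\xi_3=0$, where $N_i=1+c_i+\dots+c_i^{a_i-1}$. This equation imposes three independent conditions, since $(c_1-1)\mathfrak g+(c_2-1)\mathfrak g=\mathfrak g$.

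If $\rho(c_i)$ is diagonalizable, then $N_i$ is $a_i$ times a projection onto a line. Otherwise $\rho(c_i)$ is unipotent, $\ell\mid a_i$, and $N_i$ is a multiple of $(c_i-1)^{\ell-1}=0$. Therefore
$$\dim H^1(\Gamma;\mathfrak g)=\sum_i\dim\ker N_i-6=\#\{i: a_i=0\text{ in }\mathbb F\}.$$

*The condition on $f'$.* We have $\dim H^1(F;\mathfrak g)=2+2-3=1$. Fix $x$ and conjugate $y$ by $1+\varepsilon A$, where $\varepsilon^2=0$ and $\operatorname{tr}(A(yx-xy))=1$. This changes $\lambda$ to $\lambda+\varepsilon$, so it defines a cocycle $\xi$ spanning $H^1(F;\mathfrak g)$. The component of $\xi(w)$ along the line fixed by $w$ is a non-zero constant times $f'(\lambda)$.

If $f'(\lambda)=0$, then $\xi(w^3)=0$. So $\xi$ descends to $G$, and $H^1(\Gamma;\mathfrak g)\ne0$.

Suppose $f'(\lambda)\neq0$. Projection to the line fixed by $w$ identifies $H^1(\partial M;\mathfrak g)$ with $\operatorname{Hom}(\pi_1\partial M,\mathbb F)$. The image of $H^1(M;\mathfrak g)$ is isotropic for the cup product, so it has dimension at most one. It is therefore spanned by the restriction of $\xi$, which vanishes on $\beta$ and not on $\alpha$.

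Now let $\eta\in H^1(\Gamma;\mathfrak g)\subset H^1(M;\mathfrak g)$. Its restriction to $\partial M$ vanishes on $\alpha$, so this restriction is zero. In particular $\eta(\beta)=0$, so $\eta$ descends to $F$ and is a multiple of $\xi$. Restricting to $\partial M$ again shows that $\eta=0$. ∎

*Proof of Proposition 4.1.* Take $\mathbb F=\mathbb C$. By Lemma 4.2, all roots of $f^2-1$ are simple. As $f^2-1$ is even, $0$ is not a root.

At a root $\lambda$, the elements $\rho(c_1),\rho(c_2),\rho(c_1c_2)$ have finite order and hence real traces. So all traces of $\rho$ are real, and $\lambda$ is real. By (1), $|f(\lambda)|\ge2$ for real $|\lambda|\ge2$. Thus all roots of $f^2-1$ lie in $(-2,2)$.

Put $u=t^2$. By Kronecker's theorem,
$$\Pi(u):=u^k\big(f(t+t^{-1})^2-1\big)=\prod_{m\in\Lambda}\Phi_m(u),$$
where the $\Phi_m$ are distinct cyclotomic polynomials and $\Lambda\subset\{3,4,5,\dots\}$. Comparing coefficients of $u^{2k-1}$ gives
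$$2r=-\sum_{m\in\Lambda}\mu(m), \tag{2}$$
where $\mu$ is the Möbius function.

Suppose $r\ge1$. Among integers $m\ge3$ whose only prime factors are 2 and 3, only $m=3$ has $\mu(m)=-1$. So by (2), some $m\in\Lambda$ has a prime factor $\ell\ge5$.

Reduce modulo $\ell$. Then $\Pi$ has a root of multiplicity at least $\ell-1\ge4$. Since $t\mapsto t+t^{-1}$ has degree 2, the polynomial $f^2-1$ has a multiple root. Lemma 4.2 gives $\ell\mid a_1a_2a_3$. Applying the lemma again shows that *every* root of $f^2-1$ is multiple.

A root of $f^2-1$ of multiplicity $n\ge2$ is a root of $f'$ of multiplicity at least $n/2$. So $f'$ has at least $k$ roots counted with multiplicity, and hence $f'=0$ modulo $\ell$. Thus $\ell\mid k$, and $f$ and $\Pi$ are $\ell$-th powers modulo $\ell$.

For $m$ prime to $\ell$, a primitive $m$-th root of unity is a root of $\Pi$ modulo $\ell$ with multiplicity
$$\sum_{i:\ m\ell^i\in\Lambda}\varphi(\ell^i)\ \equiv\ \mathbf 1_\Lambda(m)-\mathbf 1_\Lambda(m\ell)\pmod\ell .$$
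So $m\in\Lambda$ if and only if $m\ell\in\Lambda$. The non-zero terms of (2) therefore cancel in pairs, contradicting $r\ge1$. ∎

## 5. How long strands of $K$ can stay parallel

Call a side *active* if its order is at least 3, and *passive* otherwise. By Proposition 3.1, $X_2$ is active. Let $N\in\{k,2k\}$ be the number of arcs of $K$ in active sides, and let $\nu$ be the number of families in active sides. Note that $\nu=1$ forces $p=2$.

Let $S$ be the disjoint union of one copy of $\widehat P$ for each active side. Let $Z\subset S$ be the set of $2N$ *marked points* where $K$ meets $S$. Each $z\in Z$ is the initial point of one oriented active arc.

The ends of the products $E\times I$ in active sides, with their holes filled, form a union $D\subset S$ of $2\nu$ discs. Two marked points of one sphere lie in the same disc of $D$ exactly when their arcs have the same letter. There are two fixed-point-free involutions:

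* $\tau:D\to D$ exchanges the two ends of each product.
* $\iota:S\to S$ exchanges the two copies of $\widehat P$ if $p\ge3$. If $p=2$, it exchanges the endpoints of each fibre of $X_1$, extended over the capping discs.

Put $\sigma=\iota\tau:D\to S$. On $Z$ this is the permutation sending an oriented active arc to the next one along $K$. The *$j$-segment at $z$* is the path along $K$ through the active arcs starting at $z,\sigma z,\dots,\sigma^{j-1}z$.

An *essential path* in $S$ joins marked points, has interior in $S\setminus Z$, and is not homotopic into a small neighbourhood of a marked point. It may cross itself, and its endpoints may coincide. Homotopies are through such paths. We identify these paths with paths in $(P,\partial P)$ that are not homotopic into $\partial P$.

**Lemma 5.1.** *Suppose the boundary of a singular disc in a side $X$ consists alternately of two essential paths in $P$ and two spanning arcs of the annuli $X\cap\partial M$. If $X$ is passive, the paths are homotopic to $e$ and $\iota e$ for some $e$. If $X$ is active, they are homotopic to $e$ and $\tau e$ for some $e\subset D$.*

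*Proof.* In the passive case, lift to the double cover $P\times I$.

Let $X$ be active of order $n$. Add to each path the boundary circles at its ends. The disc and the annuli then give a homotopy between two maps of a graph into $P$, each with non-abelian image in $\pi_1P$. This homotopy cannot be deformed into $P$, because letters are non-zero. By the enclosing theorem [JS, J], the disc is homotopic to a union of fibres in the characteristic $I$-bundle $\Sigma$ of $(X,P)$. We choose $\Sigma$ to contain the products $E\times I$. It remains to show that the component of $\Sigma$ containing such a product is no larger than that product.

Let $D_s$ be the disc where the arcs with letter $s$ begin. Let $B$ be the component of $\Sigma\cap P$ containing $D_s\cap P$. The $n$-fold cover of $X$ induced from $\widehat X$ is the exterior of a graph in $S^3$. Its vertices are indexed by $\mathbb Z/n$, and an arc with letter $s'$ lifts to edges from $i$ to $i+s'$. A simple closed curve $b\subset B$ lifts to the sphere around vertex $0$. Following the fibres of $\Sigma$ homotopes this lift to the sphere around vertex $s$.

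Suppose $b$ separates two marked points outside $D_s$. The corresponding edges at $0$ end at vertices other than $0$ and $s$. These other vertices, $2s,3s,\dots,(n-1)s$, are joined consecutively by edges. So some cycle of the graph uses the two edges and avoids vertex $s$. It links the lift of $b$ once, but it links no curve on the sphere around $s$. This is a contradiction.

Hence the complement of $B\cup D_s$ in $\widehat P$ is a single disc containing all marked points outside $D_s$. So $B$ is isotopic to $D_s\cap P$. ∎

### Chains

A *chain of length $j$* is a sequence of essential paths $e_1,\dots,e_j$ in $D$ with $e_{i+1}\simeq\sigma e_i$. Its reverse $\tau e_j,\dots,\tau e_1$ is also a chain.

A *disc system* is a collection of disjoint discs in $S$ covering $Z$, each containing between 1 and $k$ marked points. It *carries* the essential paths that are homotopic into it. A system $A$ is isotopic into a system $B$ exactly when every path carried by $A$ is carried by $B$.

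For any two systems $A,B$ there is a system $A\wedge B$ carrying exactly the paths carried by both. To construct it, give $S\setminus Z$ a complete, finite-area, $\iota$-invariant hyperbolic metric. Represent discs with at least two marked points by open discs with geodesic boundary, and the others by small cusp neighbourhoods. A path is then carried exactly when its geodesic representative lies in the system.

Each sphere has $2k$ marked points. So if a disc of $A$ and a disc of $B$ share a marked point, their union misses one. Their complements then meet, so every component of their intersection is a disc. Let $A\wedge B$ consist of the components that contain marked points.

Since a disc has no free involution,
$$\iota\text{ permutes the discs of }D\wedge\iota D\text{ and preserves none of them.} \tag{3}$$

Define $\mathcal D_1=D$ and $\mathcal D_{j+1}=\sigma^{-1}(\sigma D\wedge \mathcal D_j)$. Then $\mathcal D_j$ carries exactly the paths that begin a chain of length $j$. Up to isotopy, $\mathcal D_{j+1}\subset \mathcal D_j$ and $\tau \mathcal D_2=D\wedge\iota D$.

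Let $\delta_j$ be the number of discs of $\mathcal D_j$. Write $z\sim_jz'$ if $z$ and $z'$ lie in the same disc of $\mathcal D_j$. This implies $\sigma^iz\sim_{j-i}\sigma^iz'$ for $0\le i<j$.

**Lemma 5.2.** *Every chain has length at most $N-\nu$. If $\delta_2\ge6$, every chain has length at most $N-2$.*

*Proof.* We first show that $\delta_j$ is even. Reversing chains shows that the involution $\tau\sigma^{j-1}$ of $Z$ permutes the $\sim_j$-classes. Suppose it fixes the class of $z$.

* If $j=2i+1$, then $v=\sigma^iz$ satisfies $v\sim_1\tau v$, which is impossible.
* If $j=2i+2$, then $v=\sigma^iz$ satisfies $v\sim_2\tau\sigma v$. So $\tau v$ and $\iota\tau v$ lie in one disc of $D\wedge\iota D$, contrary to (3).

So the involution fixes no class, and $\delta_j$ is even.

Next we show that $\delta_{j+1}>\delta_j$ whenever $\delta_j<2N$. Otherwise $\mathcal D_{j+1}$ is isotopic to $\mathcal D_j$. Then $\sigma \mathcal D_j$ is isotopic into $\mathcal D_j$, and hence to $\mathcal D_j$, as they have equally many discs. Every path carried by $\mathcal D_j$ is now the last term of a chain of length $j$. Reversing these chains shows that $\mathcal D_j$ is invariant up to isotopy under $\tau$, and therefore under $\iota$.

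The tubes over $\mathcal D_j$ in the two sides thus join to form a solid torus $Y\subset M(\beta)$. In $Y$ the knot $K$ is a closed braid, with at least two strands because $\delta_j<2N$. So $\partial Y$ is incompressible in $Y\setminus K$ and is not parallel to $\partial M$. As $M$ is simple, $\partial Y$ either bounds a solid torus outside $Y$ or lies in a ball in $M$. The first is impossible because $F$ is not cyclic. The second is impossible because a meridian of $Y$ is an essential curve of $P$.

Finally, if a chain of length $j$ exists, some disc of $\mathcal D_j$ has at least two marked points. So
$$2\nu=\delta_1<\delta_2<\dots<\delta_j\le2N-2,$$
with all terms even. Both bounds follow, noting for $j=1$ that $\delta_2\ge6$ forces $N\ge3$. ∎

### High and low arcs

Form a graph $\Theta$ whose vertices are the discs of $D$. It has two kinds of edges.

* Each active family gives a *family edge*, joining its two discs.
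* Each pair $\{B,\iota B\}$ of discs of $D\wedge\iota D$ gives a *link edge*, joining the discs of $D$ that contain $B$ and $\iota B$.

By (3), following $K$ defines a loop in $\Theta$. It is immersed, because it alternates between the two kinds of edges. If $z\sim_jz'$, the $j$-segments at $z$ and $z'$ map to the same edge path.

Factor this loop as $K\to K_0\to\Theta$, where the first map is a $d$-fold covering of circles and the second is not a proper power. Louder and Wilton [LW] proved that an immersed loop in a finite graph $\Theta$ that is not a proper power lifts to an embedding in $\Theta\times\mathbb R$. Fix such a lift of $K_0$.

Over each family edge, $K_0$ has a highest and a lowest passage, which may coincide. Call an active arc of $K$ *high* or *low* if it maps to a highest or lowest passage, respectively.

We distinguish three cases.

* **(I)** Either $d\ge2$, or $\nu=1$ and the letters of the active arcs along $K$ are constant or alternate in sign.
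* **(II)** $d=1$ and $\nu\ge2$.
* **(III)** $d=1$, $\nu=1$, and the letters are neither constant nor alternating.

**Lemma 5.3.** *Let $z,z'$ be the endpoints of the first path of a chain of length $j$.*

*(a) In case (I), if $j+1>N/2$, then $\sigma^iz\sim_1\sigma^iz'$ for all $i\in\mathbb Z$.*

*(b) In cases (II) and (III), $j\le N-2$, and the $j$-segment at $z$ does not contain both a high arc and a low arc.*

*Proof.* Two different lifts to $K_0$ of one edge path in $\Theta$ differ at every parameter value. So one lies above the other throughout. Consequently, if $z\sim_j v$ and the $j$-segment at $z$ contains a high and a low arc, then $z$ and $v$ give the same oriented arc of $K_0$.

(a) If $d\ge2$, then $j\ge N/d$, so the segment contains a high and a low arc. Apply the observation with $v=z'$. If $\nu=1$ and the letters are constant or alternating, then $\sigma$ preserves or exchanges the two $\sim_1$-classes, and the claim is immediate.

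(b) The disc of $\mathcal D_j$ containing $z$ carries an essential path, so it contains a marked point $v\neq z$. As $d=1$, the observation shows that the segment does not contain both a high and a low arc.

In case (II), Lemma 5.2 gives $j\le N-2$. In case (III), the cyclic sequence of letters contains $(s,-s)$, $(-s,s)$, and two equal consecutive letters. These give three different link edges, so $\delta_2\ge6$ and Lemma 5.2 applies again. ∎

## 6. The singular annulus

Let $U\subset M(\alpha)$ be the filling solid torus, and let $C\subset\Gamma$ be the image of $\pi_1U$. The group $\Gamma/\langle\!\langle C\rangle\!\rangle$ is a quotient of $F$, so it is generated by torsion elements. As $\Gamma$ is torsion-free and non-trivial, $C\ne1$. Hence $\pi_1U$ injects into $\Gamma$.

Some element of $\Gamma\setminus C$ commutes with a non-trivial element of $C$. If $h\notin C$, take $h$. Otherwise take any element outside $C$. So there is a map of an annulus
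$$\phi:(A,\partial A)\to(M(\alpha),U)$$
that is *essential*: it is $\pi_1$-injective, and the image of a spanning arc is not homotopic into $U$ rel endpoints.

Choose an essential $\phi$ such that $\phi^{-1}(U)$ consists of a collar of $\partial A$ and $m$ discs, with $m$ minimal. Then $Q=\phi^{-1}(M)$ is planar, with two *outer* and $m$ *inner* boundary circles, and $\chi(Q)=-m$. Each inner circle maps to a multiple of $\alpha$, which is non-zero by minimality.

**Lemma 6.1.** *No essential arc of $Q$ maps to a path that is homotopic in $M$, rel endpoints, into $\partial M$.*

*Proof.* Otherwise a homotopy adds a band along the arc to $\phi^{-1}(U)$. The band cannot join the two collars, as $\phi$ is essential. If it joins a disc to a different component, it reduces $m$. So it joins a component to itself.

Suppose the band encloses a disc of $A$. That disc contains another disc of $\phi^{-1}(U)$, because the arc is essential. Since $\pi_1U$ injects, we can redefine $\phi$ to send the enclosed disc into $U$, which reduces $m$.

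Otherwise the band and a disc together contain a core curve of $A$. Cutting along this curve gives two annuli with fewer discs, and at least one of them is essential. Each case contradicts minimality. ∎

Homotope $\phi|_Q$ so that it is transverse to $P$ and each circle of $\partial Q$ either misses $\partial P$ or crosses it monotonically. As $P$ is incompressible, we may assume that no circle of $\phi^{-1}(P)$ bounds a disc in $Q$.

The arcs of $\phi^{-1}(P)$ are *edges*. They cut $Q$ into *faces*, and they cut the boundary circles that they meet into *corners*. Each corner runs along an arc of $K$, and is active or passive accordingly.

A disc face maps into one side, and the letters of its corners sum to zero. So there are no monogons, and every triangle is active. It follows that all edges are essential in $Q$. By Lemma 6.1 they map to essential paths in $P$.

An edge of an active disc face is *even* for that face if its endpoints lie in the same disc of $D$. Equivalently, the two adjacent corners of the face have opposite letters. A triangle has no even edge.

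A *gap* is a corner that does not belong to a bigon. A *zone* is the possibly empty run of corners between consecutive gaps on a boundary circle. Its *length* is the number of active corners in it.

By Lemma 5.1, a zone of length $j\ge1$ gives a chain $e_1,\dots,e_j$ along the corresponding $j$-segment of $K$. If the following gap is active, the edge next to it is homotopic to $\sigma e_j$. If the preceding gap is active, the edge next to it is homotopic to $\iota e_1$. Chains have bounded length, so every boundary circle that has corners has a gap.

Call a zone of length $j$ *long* if $j+1>N/2$. Since $\iota=\tau\sigma^{-1}$ on $Z$, Lemma 5.3(a) gives:

$(\dagger)$ *In case (I), an edge between a long zone and a gap in an active disc face is even. In particular, no gap next to a long zone lies in a triangle.*

Call a gap *critical* if it is active and both adjacent zones have length $N-1$. By Lemmas 5.2 and 5.3, critical gaps occur only in case (I) with $\nu=1$. At a critical gap of a disc face, both edges are even by $(\dagger)$. Neither is carried by $D$, since that would give a chain of length $N$.

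Assign angles to corners as follows.

| Corner | Angle |
|---|---|
| in a bigon | $0$ |
| in a triangle | $\pi/3$ |
| critical gap | $2\pi/3$ |
| any other gap | $\pi/2$ |

**Lemma 6.2.** *A disc face with $c$ corners has angle sum at most $(c-2)\pi$.*

*Proof.* This is clear for $c\le3$ and for $c\ge6$.

A pentagon with four critical corners would have five even edges. Its letters would then alternate in sign around an odd cycle, which is impossible. So a pentagon has at most three critical corners, and its angle sum is at most $3\pi$.

It remains to show that a square has no critical corner. Suppose it has one. Then $\nu=1$, so the square lies in $X_2=(E\times I)\cup W$. Two consecutive edges are even and the letters sum to zero, so all four edges are even.

Let $\mathcal T$ be the Bass–Serre tree of this decomposition of $X_2$, with vertices of types $E$ and $W$. Each $W$-vertex has $q$ cyclically ordered neighbours. Each component of the preimage of $P$ in the universal cover spans a subtree of $\mathcal T$. At any $W$-vertex, this subtree passes from one neighbour to a cyclically adjacent one.

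The piece over an $E$-vertex $v$ meets two such components, along its top and its bottom. At each $W$-vertex adjacent to $v$, their subtrees continue in different directions, because $q\ge3$. So these two subtrees meet only within distance 1 of $v$.

Lift the square, with its corners over $E$-vertices $v_1,\dots,v_4$ and the critical corner over $v_2$. The $i$-th edge lies in a component whose subtree contains the geodesic $[v_i,v_{i+1}]$. This geodesic has length divisible by 4, because the edge is even. If its length is $0$, the edge is carried by $D$. So the first two geodesics have length at least 4.

If $v_3=v_4$, then the second and fourth edges lie in the same component. So $v_1$ belongs to both subtrees at $v_2$, which is impossible. Similarly $v_4\ne v_1$. Thus all four geodesics have length at least 4, and consecutive ones overlap in length at most 1. Their concatenation cannot be a closed path in a tree. ∎

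**Lemma 6.3.** *Each inner boundary circle has angle sum at least $2\pi$.*

*Proof.* The circle runs $\Delta'$ times around $K$, where $\Delta'$ is a positive multiple of $\Delta$. Let $g$ be its number of gaps. If $g\ge6$ we are done.

A *step* is a zone together with the following gap. Its *size* is its number of active corners. The sizes of the $g$ steps add up to $\Delta'N\ge3N$.

*Case (I).* Every step has size at most $N$, and at most $N/2$ if its zone is not long. So $g\ge3$. By $(\dagger)$, gaps next to long zones have angle at least $\pi/2$.

* If $g=3$, all steps have size $N$. So all three gaps are critical, and the angle sum is $2\pi$.
* If $g=4$, at least two zones are long. If every gap is next to a long zone, we are done. Otherwise exactly two zones are long and they are consecutive. Both of their steps must have size $N$, so the gap between them is critical. The angle sum is then at least $2\pi/3+\pi/2+\pi/2+\pi/3=2\pi$.
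* If $g=5$, some zone is long. The angle sum is at least $2(\pi/2)+3(\pi/3)=2\pi$.

*Case (II).* We claim that the cyclic sequence of active arcs contains two disjoint intervals, each containing a high and a low arc. If some family consists of one arc, take that arc and its complement. Otherwise two families provide four distinct arcs, two high and two low. In any cyclic order, these split into two consecutive pairs, each with one high and one low arc. This proves the claim.

By Lemma 5.3(b), every passage of the circle over either interval contains a gap. So $g\ge2\Delta'\ge6$.

*Case (III).* There is one high arc and one low arc, and they are distinct. Call the $2\Delta'$ corners over them *extreme*. By Lemma 5.3(b), a zone contains at most one extreme corner.

A step with two extreme corners must therefore end in an extreme gap. The preceding gap is not extreme, since the zone would then have length $N-1$. So the preceding step has at most one extreme corner. Hence at most half of the steps have two, and
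$$2\Delta'\le 3g/2 .$$

If $\Delta'\ge4$, then $g\ge6$. If $\Delta'=3$, then $g\ge4$. In that case $p=2$, $\Delta=3$ and the letters are not constant, so Proposition 4.1 gives $q\ge4$. Three letters $\pm s$ then cannot sum to zero in $\mathbb Z/q$. So there are no triangles, and every gap has angle at least $\pi/2$. ∎

*Proof of Theorem B.* Let $c(B)$ denote the number of corners of a face $B$. Cutting $Q$ along its edges gives
$$\sum_B\pi\big(c(B)-2\chi(B)\big)=-2\pi\chi(Q)=2\pi m .$$
By Lemma 6.2, the angle sum of a disc face is at most its term in this sum. The same holds for every other face, with strict inequality if that face has a corner. So the total of all angles is at most $2\pi m$.

By Lemma 6.3, the inner circles alone contribute at least $2\pi m$. Hence equality holds throughout. The outer circles therefore have no gaps, and so no corners. Also, no face other than a disc has a corner.

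The face containing an outer circle is not a disc. It therefore has no corners, so it is all of $Q$. Inner circles always have corners, so $m=0$.

Thus $\phi$ gives a $\pi_1$-injective singular annulus in $(M,\partial M)$ whose spanning arc is not homotopic into $\partial M$. This is impossible, because the peripheral subgroup of the hyperbolic manifold $M$ is malnormal. Hence $\Delta\le2$. ∎
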